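\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\makeatletter
\let\c@equation=\c@subsection
\makeatother
\renewcommand{\theequation}{\thesubsection}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Hbar}{\overline{\mathcal{H}}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\Serre}{\mathsf{e}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
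\newcommand{\sP}{\mathsf{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\bM}{\mathbf{M}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{The Hodge filtration of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $\M_{g,n}$, $2g-2+n>0$, be the moduli stack of smooth complex curves of genus $g$ with $n$ marked points, and let $\Mbar_{g,n}$ be its compactification by stable curves. The $\SS_n$-equivariant Serre polynomial of $\M_{g,n}$ is the symmetric function
$$
\Serre(\M_{g,n}) = \frac1{n!}\sum_{\sigma\in\SS_n} p_\sigma \sum_{i,a,b} (-1)^i u^av^b \Tr\bigl(\sigma|H^i_c(\M_{g,n},\C)^{a,b}\bigr),
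$$
where $p_\sigma$ has one factor of the power sum $p_k$ for each $k$-cycle of $\sigma$.

Getzler \cite{Getzler} calculated the equivariant Serre polynomials of configuration spaces as a step towards those of the moduli spaces of curves. He went on to treat genus one \cite{Resolving}, and genus two follows from work of Petersen \cite{Petersen}. In arbitrary genus, there are formulas for the value at $u=v=1$ (Harer and Zagier \cite{HZ}, Gorsky \cite{Gorsky}), for the value at $u=v=0$ \cite{CFGP}, and for the terms of a few low weights (see for example \cite{PW}). In this paper, we calculate the polynomial
$$
\chi_y(\M_{g,n}) = \Serre(\M_{g,n})\big|_{u=y,\,v=1}
$$
for all $g$ and $n$. Up to the sign of $y$, this is the equivariant Hirzebruch genus.

This specialization keeps the Hodge filtration and forgets the weight filtration. It loses nothing when $\Serre(\M_{g,n})$ is a polynomial in $uv$. By work of Canning, Larson, Payne and Willwacher, the cohomology of $\M_{g,n}$ is of Tate type precisely when $g=0$ or $3g+2n<25$ (see \cite[Theorem 1.1]{BCPS}). Bergstr\"om, Canning, Petersen and Schmitt \cite{BCPS} pose the problem of finding the polynomials in this range. Combining large computer calculations in tautological rings with point counts, they reduce the list of unknown cases to
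$$
(g,n) = (5,4),\ (6,2),\ (6,3),\ (7,0),\ (7,1),\ (8,0).
$$
Our theorem gives one formula for all of them, and it involves neither tautological relations nor point counts.

The formula is built from a single family of power series. If $\eta=e^{2\pi ij/m}$ is a primitive $m$th root of unity, let
$$
\sR_\eta(z,y) = \frac{e^{\pi i s(j,m)+z/24}}{\sqrt m}\,
\exp\Bigl( \sum_{d=0}^\infty \sum_{\nu=1}^m \frac{B_{d+1}(\nu/m)}{(d+1)!}\Li_{1-d}(y\eta^\nu)\,(mz)^d \Bigr).
$$
Here $s(j,m)$ is the Dedekind sum, $B_d$ is the Bernoulli polynomial, and $\Li_s(y)=\sum_{r\ge1}y^r/r^s$. (This is the regular factor in the asymptotic expansion of $\prod_{\nu\ge1}(1-yq^\nu)/(1-q^\nu)$ at $q=\eta e^z$, though we will not need this.) Put $\eta^*=e^{2\pi i\bar\jmath/m}$, where $j\bar\jmath\equiv1\pmod m$. Writing $q=\eta e^z$ and $q'=\eta'e^{z'}$, define for $k\ge1$
\begin{align*}
\sT_{k,\eta}(z) &= p_k\,\sR_\eta(z,y^k) + \hbar^{-k}\Bigl( \frac{1-q}{1-y^kq}\,\sR_\eta(z,y^k) + \delta_{\eta,1}\,z \Bigr), \\
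\sP_{k,\eta,\eta'}(z,z') &= k\Bigl( \frac{(1-y^k)qq'}{1-qq'}\,\sR_\eta(z,y^k)\,\sR_{\eta'}(z',y^k) + \frac{\delta_{\eta\eta',1}}{m(z+z')} \Bigr).
\end{align*}
The poles along $z+z'=0$ cancel.

A \emph{cyclic graph} $\Gamma$ is a connected graph with unlabelled legs, carrying the following data. Each vertex, of valence $l$, has a genus $h\ge0$ with $2h-2+l>0$, and an order $N\ge1$. Each flag at this vertex has a label $\eta$ with $\eta^N=1$; if $m$ is the order of $\eta$, we call $k=N/m$ the \emph{length} of the flag. We require that
\begin{enumerate}
\item the two flags of an edge have the same length;
\item at each vertex, the product of the numbers $\eta^*$ over the flags is $1$.
\end{enumerate}
Automorphisms preserve these data, and may permute the legs. The weight of $\Gamma$ is
$$
W(\Gamma) = \prod_{\text{vertices}} N^{2h-1}\hbar^{N(2h-2+l)} \int_{\prod\Mbar_{h,l}} \ \prod_{\text{legs}}\sT_{k,\eta}(z) \prod_{\text{edges}} \sP_{k,\eta,\eta'}(z,z'),
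$$
where the variable at a flag is $z=\psi/m^2$, and $\psi$ is the first Chern class of the cotangent line. Thus, $W(\Gamma)$ involves only the intersection numbers determined by the Witten--Kontsevich theorem \cite{Kontsevich}. Let $p_r\circ{}$ be the substitution $p_k\mapsto p_{rk}$, $y\mapsto y^r$, $\hbar\mapsto\hbar^r$.

\begin{theorem*}
Let $\sW$ be the part of $\sum_\Gamma W(\Gamma)/|\Aut\Gamma|$ of positive degree in $\hbar$, where $\Gamma$ runs over the cyclic graphs. Then
$$
\sum_{2g-2+n>0}\hbar^{2g-2+n}\chi_y(\M_{g,n}) = \sum_{r=1}^\infty\frac{\mu(r)}{r}\,p_r\circ\sW .
$$
\end{theorem*}

We obtain from this formulas for the number of curves of genus $g\le8$ over any finite field, for the Betti numbers of $\Mbar_7$, $\Mbar_{6,2}$ and $\Mbar_{5,4}$, and for the dimensions of spaces of vector-valued Teichm\"uller modular forms in every genus. The sum may be rewritten in terms of the Witten--Kontsevich tau-function, and evaluated in $\exp(O((g+n)^{3/4}))$ arithmetic operations, although the number of boundary strata of $\Mbar_g$ grows factorially.

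We do not determine the dependence of $\Serre(\M_{g,n})$ on both variables outside the Tate range. Nor have we evaluated the six cases above numerically, which is a task for a computer; the examples in Section 5 were done by hand.

The proof applies Kawasaki's Riemann--Roch theorem to the logarithmic de Rham complex of $\Mbar_{g,n}$. The idea of organizing Kawasaki's formula on a moduli space of curves as a graph sum, with one power series for each root of unity, is due to Givental and Tonita \cite{GT} in genus zero and to Givental \cite{Givental} in all genera, who use it in quantum $K$-theory. Giacchetto, Lewa\'nski and Norbury \cite{GLN} derived the orbifold Euler characteristic of $\M_{g,n}$ from Chiodo's formula; this corresponds to the identity automorphism at $y=1$. See also Ellis-Bloor \cite{EB} for twisted Hirzebruch genera in genus zero. What we add is the explicit evaluation for the de Rham complex, in which the contributions of the cotangent bundle, of the boundary and of the automorphisms all reduce to the two series $\sT$ and $\sP$.

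Section 1 expresses $\chi_y$ as an integral over the stack of curves with an automorphism, and Section 2 collects the properties of $\sR_\eta$ that we need. In Section 3, we evaluate the corresponding integral over a space of cyclic covers, and in Section 4, we decompose the stack of curves with an automorphism into such spaces. The theorem is proved in Section 5. Section 6 contains the applications.

\section{The Riemann--Roch formula}

\subsection{A multiplicative class}
For a root of unity $\zeta$, let
$$
c_\zeta(x,y)=\frac{1-y\zeta e^x}{1-\zeta e^x}\quad(\zeta\ne1),\qquad c_1(x,y)=\frac{x(1-ye^x)}{e^x-1}.
$$
Let $f_\zeta=\log c_\zeta$, a power series in $x$ and $y$. Its constant term is $0$ if $\zeta=1$, and otherwise is the principal value of $-\log(1-\zeta)$. The identity $\sum_{\zeta^k=\theta}\log(1-t\zeta)=\log(1-t^k\theta)$, valid for $|t|<1$, implies that
\begin{equation}\label{distribution}
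\sum_{\zeta^k=\theta} f_\zeta(x,y) = f_\theta(kx,y^k)-\delta_{\theta,1}\log k .
\end{equation}
We write $f^{(d)}_\zeta(y)$ for the $d$th derivative of $f_\zeta$ in $x$ at $x=0$.

Let $E$ be a vector bundle with an automorphism $\sigma$ of finite order, and eigenbundles $E_\zeta$. In cohomology with complex coefficients, define
$$
\ch_\sigma(E)=\sum_\zeta\zeta\ch(E_\zeta),\qquad
\cc_y(E)=\exp\Bigl(\sum_\zeta\sum_{d=0}^\infty f^{(d)}_\zeta(y)\ch_d(E_\zeta)\Bigr).
$$
Thus, $\cc_y(E)$ is the product of the factors $c_\zeta(x,y)$ over the Chern roots $x$ of the bundles $E_\zeta$. Suppose that $E$ is the sum of $k$ line bundles with Chern class $x$, which $\sigma$ permutes cyclically, and that $\sigma^k$ acts by $\theta$. The eigenvalues of $\sigma$ are then the $k$th roots of $\theta$, and by \eqref{distribution},
\begin{equation}\label{orbit}
\cc_y(E)=k^{-\delta_{\theta,1}}\,c_\theta(kx,y^k).
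\end{equation}

\subsection{Curves with an automorphism}
Let $\CX$ be the stack of finite disjoint unions $C$ of stable curves, with an unordered set $S$ of marked points. Let $w(C)$ be the sum of $2g-2+n$ over the connected components. Denote by $D\subset\CX$ the divisor of singular curves, by $\Omega^1$ the cotangent bundle, and by
$$
\Omega=\Omega^1(\log D)=\pi_*\omega^{\otimes2}(S)
$$
the logarithmic cotangent bundle; here $\pi$ is the universal curve and $\omega$ its relative dualizing sheaf.

Let $\CI$ be the stack of pairs $(C,\sigma)$, where $\sigma$ is an automorphism of $(C,S)$ which permutes the connected components transitively. It is open and closed in the inertia stack of $\CX$. We let $\sigma$ act on differentials by pullback, and define $p_\sigma$ by its action on $S$. Put
$$
\bM=\sum_{2g-2+n>0}\hbar^{2g-2+n}\chi_y(\M_{g,n}).
$$

\begin{proposition}\label{RR}
We have
$$
\sum_{r=1}^\infty\frac1r\,p_r\circ\bM=\int_\CI\hbar^{w(C)}p_\sigma\,\Phi,\quad\text{where}\quad
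\Phi=\cc_y(\Omega)\,\cc_0(\Omega^1-\Omega)\,\ch_\sigma\CO(-D).
$$
\end{proposition}
\begin{proof}
Let $X=\Mbar_{g,n}^r$, $U=\M_{g,n}^r$ and $G=\SS_n\wr\SS_r$. By mixed Hodge theory (\cite{Deligne}, and \cite{Steenbrink} for orbifolds), there is a $G$-equivariant isomorphism
$$
\gr_F^aH_c^{a+b}(U,\C)\cong H^b(X,\Lambda^a\Omega\otimes\CO(-D)).
$$
Hence the $G$-equivariant $\chi_y$ of $U$ is the Euler characteristic of $E=\Lambda_{-y}\Omega\otimes\CO(-D)$.

The Riemann--Roch theorem of Kawasaki \cite{Kawasaki} and To\"en \cite{Toen} expresses the Euler characteristic of a bundle $E$ on a smooth proper Deligne--Mumford stack as the integral over the inertia stack of $\ch_\sigma(E)\Td/\ch_\sigma(\Lambda_{-1}N^\vee)$. Here $\Td$ is the Todd class of the inertia stack and $N$ is its normal bundle. The invariant part of $\Omega^1$ is the cotangent bundle of the inertia stack, and the rest is $N^\vee$, so the integrand equals $\ch_\sigma(E)\cc_0(\Omega^1)$. For our bundle $E$ this is $\Phi$, because $\ch_\sigma(\Lambda_{-y}\Omega)=\cc_y(\Omega)/\cc_0(\Omega)$.

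Apply the theorem on $[X/G]$ to the twists of $E$ by representations of $G$. For every class function $\phi$ on $G$ which is invariant under inversion, we find that
$$
\frac1{|G|}\sum_{\gamma\in G}\phi(\gamma)\Tr\bigl(\gamma|\chi(X,E)\bigr)=\int_{I[X/G]}\phi(\sigma)\,\Phi .
$$
Take $\phi(\gamma)=p_\gamma$ if $\gamma$ permutes the $r$ factors cyclically, and $\phi(\gamma)=0$ otherwise. By the K\"unneth theorem, the left-hand side is $\frac1rp_r\circ\chi_y(\M_{g,n})$. Now sum over $g$, $n$ and $r$.
\end{proof}

\section{Power series attached to roots of unity}

\begin{lemma}\label{R}
If $\eta$ has order $m$, then
\begin{gather*}
\log\sR_\eta(z,y)=-\tfrac12\log m-\sum_{d=0}^\infty\sum_{\nu=1}^m\frac{B_{d+1}(\nu/m)}{(d+1)!}\,f^{(d)}_{\eta^\nu}(y)\,(mz)^d, \\
\sR_\eta(z,y)\,\sR_{\eta^{-1}}(-z,y)=\frac1{m(1-y)} .
\end{gather*}
\end{lemma}
\begin{proof}
Since $f_\zeta^{(d)}(y)=f_\zeta^{(d)}(0)-\Li_{1-d}(y\zeta)$, it suffices to prove the first formula at $y=0$. The difference $f_\zeta(x,0)-f_{\zeta^{-1}}(-x,0)$ equals $-x$ plus a constant. Also, $B_{d+1}(1-\alpha)=(-1)^{d+1}B_{d+1}(\alpha)$, and $B_{d+1}(0)=B_{d+1}(1)$ if $d>0$. Pairing $\nu$ with $-\nu$ modulo $m$, we see that the terms with $d\ge2$ cancel, and that the terms with $d=1$ contribute
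$$
\tfrac14\sum_{\nu=1}^mB_2(\nu/m)\,mz=z/24 .
$$
For $0<\theta<1$, we have $\log(1-e^{2\pi i\theta})=\log(2\sin\pi\theta)+\pi iB_1(\theta)$. In the terms with $d=0$, the real parts therefore cancel, and the imaginary parts sum to $\pi is(j,m)$.

For the second formula, pair the term $\nu<m$ for $\eta$ with the term $m-\nu$ for $\eta^{-1}$; these cancel. The terms $\nu=m$ contribute $-f_1^{(0)}(y)=-\log(1-y)$, since $B_{d+1}(1)=0$ for even $d>0$.
\end{proof}

The second formula shows that $\sP_{k,\eta,\eta'}$ is a power series in $z$ and $z'$.

Let $\kappa_d$ be the Arbarello--Cornalba classes on $\Mbar_{h,l}$, so that $\kappa_0=2h-2+l$, and put
$$
\sK(y)=\exp\Bigl(\sum_{d=0}^\infty\frac{B_{d+1}(2)}{(d+1)!}f_1^{(d)}(y)\,\kappa_d\Bigr),\qquad
\sD(z,y)=z+\frac{1-e^z}{1-ye^z}\,\sR_1(z,y).
$$
The term of degree zero in $\sK(y)$ is $(1-y)^{3\kappa_0/2}$. The series $\sD$ is divisible by $z$, and its linear coefficient $1-(1-y)^{-3/2}$ is divisible by $y$.

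\begin{lemma}\label{kappa}
If $A$ is a power series in $\psi_1,\dots,\psi_l$, then
$$
\int_{\Mbar_{h,l}}\sK(y)\,A=\sum_{s=0}^\infty\frac1{s!}\int_{\Mbar_{h,l+s}}A\,\prod_{i=l+1}^{l+s}\sD(\psi_i,y).
$$
\end{lemma}
\begin{proof}
By Kaufmann, Manin and Zagier \cite{KMZ}, together with the dilaton equation for the term $d=0$, such an identity holds for $\exp(\sum t_d\kappa_d)$, with $\sD$ replaced by $z(1-\exp(-\sum t_dz^d))$. In our case, the relation $B_{d+1}(2)=B_{d+1}(1)+d+1$ and Lemma \ref{R} give $\sum t_dz^d=f_1(z,y)-\log\sR_1(z,y)$, and we obtain $\sD$.
\end{proof}

\section{Cyclic covers}

\subsection{Admissible covers}
Fix $N\ge1$, integers $h$ and $l$ with $2h-2+l>0$, and $N$th roots of unity $\eta_1,\dots,\eta_l$. Let $m_i$ be the order of $\eta_i$, and $k_i=N/m_i$. Let $\Hbar$ be the stack of admissible $\Z/N$-covers $C\to B$ of the following kind. The base $(B,b_1,\dots,b_l)$ is a stable curve of genus $h$, and $C$ need not be connected. The cover is unramified away from the points $b_i$ and the nodes. If $\sigma$ is the generator of $\Z/N$, the fibre over $b_i$ is an orbit of length $k_i$, and $\sigma^{k_i}$ acts on its cotangent lines by $\eta_i$.

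This stack is smooth and proper, and its boundary is a divisor with normal crossings \cite{ACV}. The monodromy around $b_i$ is the element of the stabilizer which acts on the cotangent line by $e^{2\pi i/m_i}$, up to a sign convention common to all points. Under $\sigma\mapsto e^{2\pi i/N}$, it corresponds to $\eta_i^*$. Thus $\Hbar$ is empty unless $\prod\eta_i^*=1$. In that case, it has degree $N^{2h-1}$ over $\Mbar_{h,l}$, since there are $N^{2h}$ covers of a smooth base, each with automorphism group $\Z/N$.

The classes $\psi_i$ and $\kappa_d$ are pulled back from $\Mbar_{h,l}$. A cotangent line of $C$ over $b_i$ has Chern class $\psi_i/m_i$. On $\Hbar$, we write
$$
z_i=k_i\psi_i/m_i=N\psi_i/m_i^2,\qquad q_i=\eta_ie^{z_i}.
$$

Let $\iota$ be the map to $\Hbar$ from the normalization of its boundary, which parametrizes covers with a chosen orbit of nodes. The two branches of such a node have the same length $k$, and labels $\eta'$ and $\eta''$ of order $m=N/k$ with $\eta'\eta''=1$. The normal bundle of $\iota$ has Chern class
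$$
b=-(\psi'+\psi'')/m=-(z'+z'')/k .
$$

More generally, call an edge of a cyclic graph \emph{balanced} if the product of its labels is $1$. The boundary strata of $\Hbar$ correspond to the cyclic graphs $\Gamma$ of total genus $h$ whose vertices have order $N$, whose edges are balanced, and whose legs are numbered and have the labels $\eta_1,\dots,\eta_l$. There are $k$ equivariant bijections between two orbits of length $k$. Hence the normalization of the stratum is the quotient by $\Aut\Gamma$ of an \'etale cover of $\prod_v\Hbar_v$, of degree $\prod_ek_e$.

Let $P\subset C$ be the reduced preimage of $\{b_1,\dots,b_l\}$, and define
$$
E=\pi_*\omega^{\otimes2}(P),\qquad
\Theta=\cc_y(E)\,\exp\iota_*\Bigl(\frac1b\log\frac{kb}{e^{kb}-1}\Bigr).
$$

\begin{proposition}\label{cover}
For any power series $A$,
$$
\int_{\Hbar}\Theta\,A(z_1,\dots,z_l)=\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{\prod\Mbar_{h(v),l(v)}}A\,\prod_vN^{2h(v)-1}\sK_v(y^N)\prod_{i=1}^l\sR_{\eta_i}(z_i,y^{k_i})\prod_{\textup{edges}}\sP ,
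$$
where $\Gamma$ runs over the graphs just described, and on the right-hand side, the variable at each flag is $z=\psi/m^2$.
\end{proposition}
\begin{proof}
For $\zeta^N=1$ and a flag with label $\eta$, order $m$ and length $k$, let $\alpha(\zeta)=\nu/m$, where $\eta^\nu=\zeta^k$ and $1\le\nu\le m$. Near a point of $P$, the sheaf $\omega^{\otimes2}(P)$ is spanned by the sections $t^\nu(dt/t)^2$ with $\nu\ge1$, and $\omega(P)$ is the pullback of $\omega_B(\sum b_i)$. It follows that $E_\zeta$ is the direct image of an $N$th root of
$$
\textstyle\omega_B(\sum b_i)^{\otimes2N}\bigl(-\sum N\alpha_i(\zeta)\,b_i\bigr).
$$
There is no higher direct image, since $(C,P)$ is stable. Chiodo's formula \cite{Chiodo} for the Chern character of such a direct image reads
$$
(d+1)!\,\ch_d(E_\zeta)=B_{d+1}(2)\,\kappa_d-\sum_{i=1}^lB_{d+1}(\alpha_i)\,\psi_i^d-\iota_*\frac{B_{d+1}(\alpha')\,\psi'^{\,d}+B_{d+1}(\alpha'')\,\psi''^{\,d}}{b},
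$$
where the last term is omitted if $d=0$.

Multiply by $f_\zeta^{(d)}(y)/(d+1)!$, sum over $\zeta$ and $d$, and exponentiate. By \eqref{distribution} with $k=N$, the first term gives $N^{-3\kappa_0/2}\sK^{(N)}$, where $\sK^{(N)}$ is $\sK(y^N)$ with $\kappa_d$ replaced by $N^d\kappa_d$. In the term for a flag, group together the roots $\zeta$ with $\zeta^k=\eta^\nu$. By \eqref{distribution} and Lemma \ref{R}, we obtain
$$
\sqrt k\,\sqrt m\;\sR_\eta(z,y^k)=\sqrt N\,\sR_\eta(z,y^k).
$$
The factor $\sqrt k$ comes from the term $-\log k$ in \eqref{distribution}. The boundary term is the logarithm of the same expression for the two branches, less its constant term, divided by $b$. This constant term is given by Lemma \ref{R}. Therefore
$$
\Theta=N^{-3\kappa_0/2}\,\sK^{(N)}\prod_{i=1}^l\sqrt N\,\sR_{\eta_i}(z_i,y^{k_i})\cdot\exp(\iota_*\phi),
$$
where
$$
e^{b\phi}=m(1-y^k)\,\sR_{\eta'}(z',y^k)\,\sR_{\eta''}(z'',y^k)\,\frac{kb}{e^{kb}-1}.
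$$

By the self-intersection formula for a divisor with normal crossings, $\exp(\iota_*\phi)$ is the sum over the strata of the pushforwards of $\prod_e(e^{b\phi}-1)/b$; compare \cite{JPPZ}. Since $e^{-kb}=q'q''$, we have
$$
k\cdot\frac{e^{b\phi}-1}b=N\,\sP_{k,\eta',\eta''}(z',z''),
$$
and the factor $k$ on the left is supplied by the degree of the \'etale cover of $\prod_v\Hbar_v$. Thus every flag, whether it is a leg or part of an edge, carries a factor $\sqrt N$. The classes $\kappa_d$ restrict to the sums of the corresponding classes at the vertices.

At a vertex of genus $h'$ and valence $l'$, the integrand is a series in the classes $N^d\kappa_d$ and $N\psi/m^2$. Removing these powers of $N$ produces a factor $N^{3h'-3+l'}$, and
$$
N^{-\frac32(2h'-2+l')}\cdot N^{l'/2}\cdot N^{3h'-3+l'}=1 .
$$
What remains is the degree $N^{2h'-1}$ of $\Hbar_v$ over $\Mbar_{h',l'}$.
\end{proof}

\section{Automorphisms of stable curves}

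\subsection{Types}
Let $(C,\sigma)$ be a point of $\CI$. If a node has an orbit of length $k$, then $\sigma^k$ acts on the tensor product of the cotangent lines of its two branches by a root of unity $\xi$. Call the node \emph{rigid} if $\xi\ne1$. Locally, $\CI$ is the fixed locus of $\sigma$ in the deformation space of $C$, so the nodes which are not rigid may be smoothed equivariantly. The substack $\CI^\circ$ of pairs all of whose nodes are rigid is therefore open and dense.

Let $(C,\sigma)\in\CI^\circ$, and write the normalization of $C$ as $\coprod_vC_v$, where $C_v$ is the union of an orbit of components. If $N(v)$ is the order of $\sigma$ on $C_v$, then $C_v$ is a $\Z/N(v)$-cover of a connected smooth curve, of genus $h(v)$ say. We attach a flag to $v$ for each orbit of special points of $C_v$, with its length and its label as in Section 3. There are four kinds.
\begin{enumerate}
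\item An orbit of marked points is a \emph{marked leg}.
\item An orbit of ramification points which are neither marked nor branches of nodes is a \emph{branch leg}. It has $\eta\ne1$.
\item If the branches of an orbit of $k$ nodes form two orbits of length $k$, these make an \emph{edge}. Here $\xi=\eta\eta'$, so the edge is not balanced.
\item If the branches of an orbit of $k$ nodes form one orbit of length $2k$, this is a \emph{fold}. Here $\sigma^k$ exchanges the two branches, so $\xi=\eta\ne1$.
\end{enumerate}
We obtain a cyclic graph $G$ with three kinds of legs, which we call the \emph{type} of $(C,\sigma)$. Define the \emph{degree} of a vertex by
$$
w(v)=N(2h-2+l)-\sum_{\text{branch legs}}k .
$$
By the Riemann--Hurwitz formula, $w(v)$ is minus the Euler characteristic of the complement in $C_v$ of the marked points and the branches of nodes. Thus $w(v)>0$ and $w(C)=\sum_vw(v)$. Conversely, every graph of this form whose vertices have positive degree is a type.

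Let $\CF_G$ be the stack of tuples $(C_v)\in\prod_v\Hbar_v$, together with an equivariant bijection between the two orbits of each edge. It is \'etale over $\prod_v\Hbar_v$, of degree $\prod_ek_e$. Glue along the edges, glue each point $x$ of a fold of length $2k$ to $\sigma^kx$, forget the points of the branch legs, and stabilize. This defines a map $\rho:\CF_G\to\CI$. On the loci where the curves $C_v$ are smooth, these maps identify $\coprod_G[\CF_G/\Aut G]$ with $\CI^\circ$. Hence
\begin{equation}\label{types}
\int_\CI\hbar^{w(C)}p_\sigma\,\Phi=\sum_G\frac{\hbar^{\sum w(v)}}{|\Aut G|}\prod_{\text{marked legs}}p_k\int_{\CF_G}\rho^*\Phi .
\end{equation}

We need to know which components are contracted by the stabilization. Such a component is rational, and its image in the base is stable. Its stabilizer must therefore act on it non-trivially, with two fixed points, and there must be a free orbit of special points. As there are at most two special points which are not forgotten, the action is an involution, the fixed points belong to branch legs, and the free orbit consists of two nodes of $C_v$. (They cannot be marked points or gluing points, and two such components cannot meet, because $w(v)>0$.) So the stabilization replaces an orbit of $2k$ nodes of $C_v$, which are joined in pairs by rational curves, by an orbit of $k$ nodes which are not rigid.

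\begin{lemma}\label{pullback}
We have
$$
\rho^*\Phi=\prod_v\Theta_v\prod_{\textup{branch legs}}\frac{1-q}{1-y^kq}\prod_{\textup{edges}}\frac{(1-y^k)qq'}{1-qq'}\prod_{\textup{folds}}\frac{(1-y^{k/2})q}{1-q},
$$
where in each factor, $k$ is the length of the flag.
\end{lemma}
\begin{proof}
First consider $\cc_y(\Omega)$. The contraction of rational curves with two nodes does not change $\pi_*\omega^{\otimes2}(S)$, so we may calculate this bundle before stabilizing. Let $R_v\subset C_v$ be the set of points of the branch legs, and $S_v=P_v\setminus R_v$. Taking the leading coefficient of a quadratic differential at the rigid nodes, and at the points of $R_v$, we obtain equivariant exact sequences
\begin{gather*}
0\to\bigoplus_v\pi_*\omega^{\otimes2}(S_v)\to\rho^*\Omega\to\bigoplus_{\text{rigid nodes}}\CO\to0, \\
0\to\pi_*\omega^{\otimes2}(S_v)\to E_v\to\bigoplus_{x\in R_v}T^*_x\to0 .
\end{gather*}
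Here $\sigma$ permutes the copies of $\CO$. By \eqref{orbit}, $\cc_y(\rho^*\Omega)$ is the product of the classes $\cc_y(E_v)$, a factor $(1-q)/(1-y^kq)$ for each branch leg, and a factor $(1-y^k)/k$ for each orbit of $k$ rigid nodes.

Next consider $\cc_0(\Omega^1-\Omega)\ch_\sigma\CO(-D)$. The quotient $\Omega/\Omega^1$ is the direct image of the structure sheaf of the normalization of $D$. Locally, $D$ has one branch $D_i$ for each node, and
$$
\Omega^1-\Omega=\sum_i\bigl(\CO(-D_i)-\CO\bigr),\qquad\CO(-D)=\bigotimes_i\CO(-D_i).
$$
By \eqref{orbit}, an orbit of $k$ branches with $c_1(\CO(-D_i))=x$ contributes
$$
\frac{k\,\xi e^{kx}}{1-\xi e^{kx}}\quad\text{if $\xi\ne1$},\qquad\frac{kx\,e^{kx}}{e^{kx}-1}\quad\text{if $\xi=1$}.
$$

The rigid nodes form a finite \'etale cover of $\CF_G$, and $\CO(-D_i)$ pulls back to the tensor product of the two cotangent lines. Thus $\xi e^{kx}=qq'$ for an edge, and $\xi e^{kx}=q$ for a fold. Combined with the factors $(1-y^k)/k$ above, this gives the stated factors for edges and folds.

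The remaining branches pull back to the boundary divisors of the stacks $\Hbar_v$. If no component is contracted along the divisor, the pullback is reduced and $x=-b$, so the contribution is $kb/(e^{kb}-1)$. Otherwise, the smoothing parameter of a node of the stable curve is the product of those of two nodes of $C_v$. Then $x=-2b$, while the orbit of nodes of $C_v$ has length $2k$. In both cases, the contribution is $kb/(e^{kb}-1)$, with $k$ now the length of the orbit of nodes of $C_v$.

The branches of the boundary need not be globally defined, but $\iota$ is unramified, and the Riemann--Roch formula for $\iota$ gives $\ch(\iota_*\CO)=\iota_*((1-e^{-b})/b)$. The same formula holds for each eigensheaf of $\sigma$, since these differ by torsion line bundles, and it holds with $e^{-2b}$ in place of $e^{-b}$ for the doubled divisor. The logarithm of the product of the contributions is therefore $\iota_*\bigl(b^{-1}\log(kb/(e^{kb}-1))\bigr)$, which completes the classes $\Theta_v$.
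\end{proof}

\section{The main result}

Each leg of a cyclic graph carries a sum of two terms. Choosing one of them, we call the leg \emph{marked} if we choose the term with $p_k$. If we choose the term with $\hbar^{-k}$, we call it a \emph{branch leg} when $\eta\ne1$, and a \emph{dilaton leg} when $\eta=1$. A dilaton leg at a vertex of order $N$ has the factor $\hbar^{-N}\sD(z,y^N)$. The exponent of $\hbar$ in the resulting term of $W(\Gamma)$ is the sum of the degrees $w(v)$, calculated after deleting the dilaton legs.

A \emph{bridge} is a vertex of genus $0$ and order $2k$ with three flags: two branch legs with $\eta=-1$, and one flag of an edge with $\eta=1$.

\begin{lemma}\label{bridge}
Let $v$ be a vertex without dilaton legs, at which there is a flag of an edge. Then $w(v)>0$, unless $v$ is a bridge, in which case $w(v)=0$. Any vertex of positive degree has $w(v)\ge N/42$.
\end{lemma}
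\begin{proof}
We have $w(v)/N=2h-2+\sum\epsilon_i$, where $\epsilon_i=1-1/m_i\ge\frac12$ for a branch leg, and $\epsilon_i=1$ for the other flags. If some $\epsilon_i$ equals $1$, this is positive, except when $h=0$, $l=3$, and there are two branch legs with $m=2$. The condition $\prod\eta_i^*=1$ then forces the third label to be $1$. The last assertion is Hurwitz's bound for the area of a hyperbolic orbifold.
\end{proof}

We can now prove the theorem of the introduction, which follows from the next statement by M\"obius inversion.

\begin{theorem}\label{MAIN}
For $w>0$ and $j\ge0$, only finitely many cyclic graphs contribute to the coefficient of $\hbar^wy^j$ in $\sum_\Gamma W(\Gamma)/|\Aut\Gamma|$, and
$$
\sum_{r=1}^\infty\frac1r\,p_r\circ\bM=\sW .
$$
\end{theorem}
\begin{proof}
We start from Proposition \ref{RR}, \eqref{types} and Lemma \ref{pullback}, and apply Proposition \ref{cover} at each vertex of each type $G$. An edge of $G$ acquires a factor $k$ from the degree of $\CF_G$, and a factor $\sR$ from each of its ends; its total factor is $\sP_{k,\eta,\eta'}$. The new edges are balanced, and also have the factor $\sP$.

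We obtain a sum over the cyclic graphs $\Gamma$, with marked legs, branch legs and folds, which become a type when their balanced edges are contracted. By the orbit--stabilizer theorem, $\Gamma$ is counted with weight $1/|\Aut\Gamma|$. The marked legs and the branch legs have the factors that they have in $\sT$, and a vertex has the factor $N^{2h-1}\hbar^{N(2h-2+l)}\sK(y^N)$. A fold of length $2k$ has the factor
\begin{equation}\label{fold}
\frac{(1-y^k)q}{1-q}\,\sR_\eta(z,y^{2k}).
\end{equation}

Next, we replace each fold by an edge leading to a bridge of order $2k$. This edge is not balanced, since $\eta\ne1$. By Lemma \ref{R},
$$
\sR_{-1}(0,y^k)^2=\frac1{2(1-y^k)},\qquad\sR_1(0,y^{2k})=(1-y^{2k})^{-1/2}.
$$
The bridge has an automorphism exchanging its legs. Together with its edge, it therefore contributes
$$
\frac12\cdot\frac{(1-y^{2k})^{3/2}}{2k}\cdot\Bigl(\frac2{1+y^k}\Bigr)^2\frac1{2(1-y^k)}\cdot2k\,(1-y^{2k})^{1/2}\frac q{1-q}\,\sR_\eta(z,y^{2k}),
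$$
which equals \eqref{fold}.

We claim that every cyclic graph with marked legs and branch legs, and of positive total degree, now occurs exactly once. Indeed, contract its balanced edges. By Lemma \ref{bridge}, each vertex of the result has positive degree or is a bridge. Such a bridge has $(h,l)=(0,3)$, so it was already a vertex of $\Gamma$. Its edge is not balanced, so it does not lead to another bridge. Replacing these bridges by folds, we obtain a type, and this inverts the construction.

Finally, Lemma \ref{kappa} replaces the class $\sK(y^N)$ at each vertex by any number of dilaton legs. The only terms of $\sum_\Gamma W(\Gamma)/|\Aut\Gamma|$ which we miss are those with a vertex that becomes unstable when its dilaton legs are deleted. If this vertex has genus $0$, it has $s$ dilaton legs and at most two other flags. Its integrand then has degree at least $s$, on a moduli space of dimension less than $s$, and the term vanishes. If it has genus $1$, it is the whole graph, and the term has degree $0$ in $\hbar$.

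By Lemma \ref{bridge}, there are finitely many graphs without dilaton legs of given positive degree. The number of dilaton legs which can contribute to a given power of $y$ is bounded, because $\sD$ is divisible by $z$ and its linear coefficient is divisible by $y$.
\end{proof}

For calculations by hand, it is best to omit the dilaton legs and keep the classes $\sK(y^N)$. The coefficient of each power of $\hbar$ is then a finite sum.

\begin{example}
The coefficient of $\hbar\,p_1$ in $\sW$ is $\chi_y(\M_{1,1})$. The following graphs contribute; in each case there is one marked leg, of length $1$. In the last three rows, we have added the contributions of two complex conjugate graphs.
$$
\renewcommand{\arraystretch}{1.9}
\begin{array}{c|l||l}
N&\text{graph}&\text{contribution}\\ \hline
1&\text{a vertex of genus $1$}&-\dfrac{1+y}{48}\\
1&\text{a vertex of genus $0$ with a loop}&-\dfrac{1+y}{48}-\dfrac{1-y}4\\ \hline
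2&\text{four legs with $\eta=-1$}&-\dfrac{1+4y+y^2}{48(1+y)}\\
2&\text{two legs with $\eta=-1$, and an edge to a bridge}&-\dfrac{1+y^2}{48(1+y)}-\dfrac{1-y}4\\ \hline
3&\text{legs of orders $3,3,3$}&(1+y)/6\\
4&\text{legs of orders $4,4,2$}&(1+y)/4\\
6&\text{legs of orders $6,3,2$}&(1+y)/6
\end{array}
$$
The totals for $N=1$ and $N=2$ agree, as they must, since every elliptic curve has the automorphism $-1$. The sum of all the rows is $y$, which is the value for the affine line.
\end{example}

\begin{example}
The coefficient of $\hbar^2p_1^2p_2$ comes from two graphs. A vertex of order $2$ with three marked legs contributes $(1+y)/8$. A vertex of order $1$, joined by an unbalanced edge to a vertex of order $2$, contributes $-(1-y)/8$. The sum $y/4$ agrees with the known value $\chi_y(\M_{0,4})=y\,s_4-s_{2^2}$, where $s_\lambda$ is the Schur function.
\end{example}

\subsection{The tau-function}
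Let
$$
\tau(\lambda;T)=\exp\Bigl(\sum_{2h-2+l>0}\frac{\lambda^{2h-2}}{l!}\int_{\Mbar_{h,l}}T(\psi_1)\cdots T(\psi_l)\Bigr)
$$
be the Witten--Kontsevich tau-function. Introduce variables $x_{k,\eta}(z)=\sum_dx_{k,\eta,d}\,z^d$, and let
$$
\Delta=\frac12\sum_{k,\eta,\eta',d,d'}\bigl([z^dz'^{\,d'}]\,\sP_{k,\eta,\eta'}\bigr)\,\frac{\partial^2}{\partial x_{k,\eta,d}\,\partial x_{k,\eta',d'}} .
$$

\begin{corollary}\label{tau}
In the degrees $1,\dots,w$ in $\hbar$, the series $\sW$ agrees with
$$
\log\Bigl(e^\Delta\prod_{N\le42w}\ \prod_{a=0}^{N-1}\tau\Bigl(N\hbar^N;\ \hbar^N\sum_{\eta^N=1}(\eta^*)^a\,x_{N/m,\eta}(\psi/m^2)\Bigr)\Bigr)\Big|_{x=\sT} .
$$
\end{corollary}
\begin{proof}
The sum over $a$ imposes the condition $\prod\eta_i^*=1$, and turns $N^{2h-2}$ into $N^{2h-1}$. By Wick's theorem, we obtain the sum over cyclic graphs whose vertices have order at most $42w$. By Lemma \ref{bridge}, no others contribute, since the order of a bridge is at most that of its neighbour.
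\end{proof}

\begin{proposition}
The polynomial $\chi_y(\M_{g,n})$ can be calculated with $\exp(O(w^{3/4}))$ arithmetic operations in a cyclotomic field, where $w=2g-2+n$.
\end{proposition}
\begin{proof}
We may work modulo $\hbar^{w+1}$ and $y^{2w}$, and treat the bridges as additional legs. Every other vertex has positive degree. By the proof of Lemma \ref{bridge}, both $Nl$ and $3h-3+l$ are $O(w(v))$, where $l$ does not count the dilaton legs.

Give the variable $x_{k,\eta,d}$ the size $km+d$, and $p_k$ the size $k$. It follows that all the monomials which occur in Corollary \ref{tau} have total size $O(w)$. There are $O(c^2)$ variables of size $c$, so for $0<\epsilon<1$, the number of these monomials is at most
$$
e^{O(\epsilon w)}\prod_{c=1}^\infty(1-e^{-\epsilon c})^{-O(c^2)}=\exp\bigl(O(\epsilon w+\epsilon^{-3})\bigr).
$$
Take $\epsilon=w^{-1/4}$. The same bound applies to the number of ways of attaching legs to a vertex. The intersection numbers that we need lie on moduli spaces of dimension $O(w)$, and the Virasoro constraints determine them in $\exp(O(w^{1/2}))$ operations. The remaining steps are products, exponentials and logarithms of truncated series, and applications of $\Delta$. Their cost is polynomial in the number of monomials.
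\end{proof}

\section{Point counts, Betti numbers and modular forms}

\subsection{Stable curves}
Let $\overline\bM$ be defined like $\bM$, with $\Mbar_{g,n}$ in place of $\M_{g,n}$, and let $\Exp(f)=\exp(\sum_rp_r\circ f/r)$ be the plethystic exponential. Theorem \ref{MAIN} says that $\Exp(\bM)=e^{\sW}$. The formula of Getzler and Kapranov \cite[Theorem 8.13]{GK} for the sum over the boundary strata now gives
\begin{equation}\label{stable}
\Exp(\overline\bM)=\exp\Bigl(\sum_{k=1}^\infty\Bigl(\frac k2\frac{\partial^2}{\partial p_k^2}+\frac\partial{\partial p_{2k}}\Bigr)\Bigr)e^{\sW}.
\end{equation}
This determines the equivariant Euler characteristic of $\Omega^a$ on $\Mbar_{g,n}$, for all $g$, $n$ and $a$.

\begin{corollary}
If $3g+2n<25$, the Serre polynomial $\Serre(\M_{g,n})$ is obtained from Theorem \ref{MAIN} by putting $y=uv$. The number of points of $\M_{g,n}$ over a field with $Q$ elements is $n!$ times the coefficient of $p_1^n$ in $\chi_y(\M_{g,n})$, at $y=Q$.

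If $g\ge3$ and $2g-2+n\le12$, the odd cohomology of $\Mbar_{g,n}$ vanishes, and the Frobenius characteristic of $H^{2i}(\Mbar_{g,n},\C)$ is the coefficient of $y^i$ in the polynomial $\chi_y(\Mbar_{g,n})$ given by \eqref{stable}.
\end{corollary}
\begin{proof}
If $3g+2n<25$, the compactly supported $\ell$-adic cohomology of $\M_{g,n}$ is of Tate type \cite[Theorem 1.1]{BCPS}. Since $\Mbar_{g,n}$ is smooth and proper over $\Z$, with a relative normal crossings boundary, the quotient of $\M_{g,n}$ by any subgroup of $\SS_n$ has a polynomial point count in all characteristics. By a theorem of Katz \cite{Katz}, the Serre polynomial of this quotient is the same polynomial, evaluated at $uv$. The quotients by Young subgroups determine the equivariant Serre polynomial.

In the second range, Canning and Larson \cite{CL} prove that the cohomology of $\Mbar_{g,n}$ is tautological. It is therefore a sum of Hodge structures of type $(i,i)$.
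\end{proof}

\subsection{Teichm\"uller modular forms}
Theorem \ref{MAIN} also yields individual Hodge numbers outside the Tate range. Let $g\ge2$, let $K$ be the canonical bundle of the stack $\Mbar_g$, and let $\EE_\lambda$ be the Schur functor of the Hodge bundle $\EE$ associated to a partition $\lambda$. Denote by $\lambda'$ the conjugate partition, and by $\chi_0$ the value of $\chi_y$ at $y=0$.

\begin{corollary}
If $\lambda$ has exactly $g$ parts, then
$$
\dim H^0(\Mbar_g,K\otimes\EE_\lambda)=(-1)^{3g-3+|\lambda|}\Bigl\langle s_{\lambda'},\ \Exp(-p_1)\sum_{n=0}^\infty\chi_0(\Mbar_{g,n})\Bigr\rangle .
$$
This is the multiplicity of the irreducible representation $V_{\lambda'}$ in $H^{3g-3+n,0}(\Mbar_{g,n})$, where $n=|\lambda|$.
\end{corollary}
\begin{proof}
The $n$th fibre power of the universal curve has toroidal, hence rational, singularities, and $\Mbar_{g,n}$ is a resolution of it. So the derived direct image of $\CO$ under $\Mbar_{g,n}\to\Mbar_g$ is the $n$th tensor power of a complex with class $\CO-\EE^\vee$. Dually, the direct image of the canonical bundle is $K\otimes\EE^{\otimes n}$, with the action of $\SS_n$ twisted by the sign. The latter fact gives the last assertion. The former, with Cauchy's formula, gives
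$$
\sum_{n=0}^\infty\chi_0(\Mbar_{g,n})=\Exp(p_1)\sum_\lambda(-1)^{|\lambda|}s_{\lambda'}\,\chi(\Mbar_g,\EE_\lambda^\vee).
$$

By Serre duality, it remains to prove that $K\otimes\EE_\lambda$ has no higher cohomology. Let $Y\to\Mbar_g$ be Looijenga's smooth projective Galois cover \cite{Looijenga}. The bundle $K$ is a direct summand of the direct image of $K_Y$, so it suffices to treat $K_Y\otimes\EE_\lambda$. Since $\lambda$ has $g$ parts, $\EE_\lambda$ is a direct summand of $\EE^{\otimes r}\otimes\det\EE$ for some $r$. As above, $K_Y\otimes\EE^{\otimes r}$ is the direct image of the canonical bundle of a smooth projective variety, namely a resolution of the $r$th fibre power of the curve over $Y$. The line bundle $\det\EE$ is nef and big. Koll\'ar's vanishing theorem \cite[Corollary 10.15]{Kollar} says that the tensor product of such a direct image with a nef and big line bundle has no higher cohomology.
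\end{proof}

\end{document}
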